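\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\MM{\mathcal{M}}
\newcommand\eps{\varepsilon}
\newcommand\ee{\mathbf{e}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}

\title[The Dirichlet series of the visits to an arc]{On the analytic continuation of the Dirichlet series of the visits of a rotation to an arc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given an irrational number $\theta$ and an arc $I$ of the circle $\RR/\ZZ$, let $\zeta_I(s)$ be the sum of $n^{-s}$ over all positive integers $n$ such that $n\theta\in I$. Hecke continued this series to the whole plane for quadratic $\theta$ and certain special arcs. We determine its domain of meromorphy for every $\theta$ and every $I$. The domain is the whole plane if and only if $\theta$ is quadratic and both endpoints of $I$ lie in $\QQ(\theta)$. In all other cases it is a half-plane, whose boundary we compute from the continued fraction of $\theta$. When $\theta$ is neither quadratic nor Liouville, it follows that $\zeta_I$ can be continued across the imaginary axis exactly when $I$ is a bounded remainder set. We also find the domain of meromorphy of the zeta function of an arbitrary inhomogeneous Beatty sequence.
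\end{abstract}

\maketitle

\section{Introduction}

A standard way to study the times at which an orbit of a dynamical system visits a given set is to collect them in a Dirichlet series. A pole at $s=1$ then records the frequency of the visits, and singularities further to the left record the fluctuations about that frequency. A continuation to the whole plane is thus a sign that the fluctuations are highly structured, and one would like to know when it exists. We consider here the case of an irrational rotation of the circle and an arc.

Fix an irrational number $\theta=[0;a_1,a_2,\dots]$, with convergents $p_j/q_j$, and an arc $I=[\gamma_1,\gamma_2)$ of $\RR/\ZZ$ of length $\beta:=\gamma_2-\gamma_1\in(0,1)$. For $\re s>1$, put
\[
\zeta_I(s):=\sum_{\substack{n\geq 1\\ n\theta\in I}}\frac{1}{n^s},\qquad Z_I(s):=\zeta_I(s)-\beta\zeta(s).
\]
Writing $\psi(x):=\{x\}-\frac12$, we have
\begin{equation}\label{eq:H-def}
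Z_I=H_{\gamma_2}-H_{\gamma_1},\qquad\mbox{where}\quad H_\gamma(s):=\sum_{n=1}^\infty\frac{\psi(n\theta-\gamma)}{n^s}.
\end{equation}

Series of this kind were introduced by Hecke \cite{Hecke} in 1922. For quadratic $\theta$, he obtained the meromorphic continuation to $\CC$ of $H_0$, and of $\zeta_I$ for the arcs $I=[0,\{N\theta\})$ with $N\in\ZZ\setminus\{0\}$. For other $\theta$, the behavior of $H_0$ depends on
\[
\tau:=\limsup_{j\to\infty}\frac{\log q_{j+1}}{\log q_j}\in[1,\infty].
\]
By the work of Behnke \cite{Behnke} and of Hardy and Littlewood \cite{HL1,HL2}, the line of convergence of $H_0$ is $\re s=1-1/\tau$, and this line is a natural boundary if $\tau>1$. Hardy and Littlewood conjectured that it is a natural boundary for $\tau=1$ as well, unless $\theta$ is quadratic. Sourmelidis \cite{Sourmelidis}, who lists the conjecture as open, transferred these results to Hecke's arcs $[0,\{N\theta\})$ and to homogeneous Beatty sequences; see also Banks \cite{Banks}. In another direction, Knill and Lesieutre \cite{KL} proved that $\sum g(n\theta)n^{-s}$ is entire when $\theta$ is Diophantine and $g$ is a real analytic periodic function of mean zero. For $g$ of bounded variation they estimated the abscissa of convergence, and they asked what happens to the continuation for more general $g$.

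We answer this question for the indicator function of an arbitrary arc, with no assumption on $\theta$. Hecke's arcs are far from typical. By theorems of Hecke, Ostrowski \cite{Ostrowski} and Kesten \cite{Kesten}, the difference $\#\{1\leq n\leq x:n\theta\in I\}-\beta x$ is bounded if and only if $\beta\in\ZZ+\theta\ZZ$, in which case $I$ is called a {\em bounded remainder set}. For all other arcs, the two terms in \eqref{eq:H-def} are not shifts of each other, and the main difficulty is that they may cancel to a varying extent at different scales.

\begin{definition}
We call the pair $(\theta,I)$ {\em quadratic} if $\theta$ is a quadratic irrational and $\gamma_1,\gamma_2\in\QQ(\theta)$. We call the line $\re s=\sigma$ a {\em natural boundary} of a function if that function is holomorphic for $\re s>\sigma$ and has no meromorphic continuation to a neighborhood of any point of the line.
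\end{definition}

Our main result is the following dichotomy.

\begin{theorem}\label{thm:main}
If $(\theta,I)$ is quadratic, then $\zeta_I$ extends meromorphically to $\CC$. In every other case, some vertical line is a natural boundary of $Z_I$.
\end{theorem}

For instance, if $\theta=(\sqrt5-1)/2$, then the arc $[0,1/3)$ gives a function meromorphic in the plane, and the arc $[0,1/\pi)$ does not.

To locate the line, let $\|x\|$ be the distance from $x$ to the nearest integer, and put
\[
\delta_j:=q_j\theta-p_j,\qquad Q_j:=1/|\delta_j|,\qquad \eta_j:=\|q_j\beta\|.
\]
Let $\MM_j$ consist of $Q_j$ and those $x\in[q_j,Q_j]$ for which $\delta_jx-q_j\gamma_1$ or $\delta_jx-q_j\gamma_2$ is an integer. This set has at most three elements, which we call {\em marks}. We define
\begin{equation}\label{eq:sigma-star}
A(j,x):=\frac{\min\{x,\eta_jQ_j\}}{q_j},\qquad
\sigma^*:=\limsup_{j\to\infty}\ \max_{x\in\MM_j}\frac{\log^+A(j,x)}{\log x},
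\end{equation}
and refer to $A(j,x)$ as the {\em amplitude} of the mark $x$.

\begin{theorem}\label{thm:line}
Suppose $(\theta,I)$ is not quadratic.
\begin{enumerate}[(i)]
\item If $\beta\notin\ZZ+\theta\ZZ$, then the natural boundary of $Z_I$ is $\re s=\sigma^*$, and this is also its line of convergence.
\item If $\beta\in\ZZ+\theta\ZZ$, then the natural boundary of $Z_I$ is $\re s=-1/\tau$.
\end{enumerate}
\end{theorem}

Note that $0\leq\sigma^*\leq1-1/\tau$. In particular $\sigma^*=0$ when $\tau=1$, as is the case for almost all $\theta$. For the half circle $I=[0,1/2)$ we have $2Z_I(s)=\sum(-1)^{\lfloor2n\theta\rfloor}n^{-s}$, and $\sigma^*$ is the upper limit of $1-\log q_j/\log q_{j+1}$ over those $j$ for which $q_j$ is odd. Since $\tau=\infty$ only for Liouville numbers, comparing the two parts of Theorem \ref{thm:line} gives an analytic counterpart of Kesten's theorem.

\begin{corollary}\label{cor:Kesten}
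Suppose $\theta$ is neither quadratic nor Liouville. Then $\zeta_I$ can be continued meromorphically to some point of the half-plane $\re s<0$ if and only if $I$ is a bounded remainder set.
\end{corollary}

Arcs of length $\theta$ correspond to Beatty sequences. For these we obtain the following result, which was proved in \cite{Sourmelidis} when $\xi=0$ and either $\alpha$ is quadratic or $\tau>1$.

\begin{corollary}\label{cor:Beatty}
Let $\alpha=1/\theta$ and $\xi\geq0$. The series $\sum_{n\geq1}\lfloor n\alpha+\xi\rfloor^{-s}$ extends meromorphically to $\CC$ if and only if $\alpha$ is quadratic and $\xi\in\QQ(\alpha)$. Otherwise its domain of meromorphy is the half-plane $\re s>-1/\tau$.
\end{corollary}

Part (ii) of Theorem \ref{thm:line} depends on the corresponding result for a single term of \eqref{eq:H-def}, which is the easier case of our argument. For $\gamma=0$ it contains the statement conjectured by Hardy and Littlewood.

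\begin{theorem}\label{thm:sawtooth}
Let $\gamma\in\RR$. If $\theta$ is quadratic and $\gamma\in\QQ(\theta)$, then $H_\gamma$ extends meromorphically to $\CC$. Otherwise the line $\re s=1-1/\tau$ is a natural boundary of $H_\gamma$.
\end{theorem}

We detect natural boundaries by the method of right limits, due to Agmon \cite{Agmon} and to Breuer and Simon \cite{BS}, which we apply to smoothed sums of the coefficients on a logarithmic scale. A continuation across a segment forces every right limit of these sums to have a gap in its spectrum. This is impossible for a non-zero function that decays exponentially in one direction, so our task is to produce such a function.

In Section \ref{sec:smoothed} we estimate the smoothed sums and prove convergence for $\re s>\sigma^*$. Section \ref{sec:quadratic} gives the continuation in the quadratic case. The natural boundaries in Theorem \ref{thm:line}(i) and Theorem \ref{thm:sawtooth} are established in Section \ref{sec:boundary}. Section \ref{sec:bounded-remainder} treats bounded remainder sets and completes the proofs.

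\section{Smoothed sums and the abscissa of convergence}\label{sec:smoothed}

We write $\ee(x):=e^{2\pi ix}$ and $\hat w(y):=\int w(x)\ee(-xy)\,dx$, and we use freely the standard facts
\[
\sgn\delta_j=(-1)^j,\qquad q_{j+1}<Q_j<2q_{j+1},\qquad q_{j+2}\geq2q_j.
\]
We treat two cases together:
\begin{align*}
f(n)&:=\psi(n\theta-\gamma_2)-\psi(n\theta-\gamma_1) &&\mbox{(the {\em arc case})},\\
f(n)&:=\psi(n\theta-\gamma_1) &&\mbox{(the {\em sawtooth case})}.
\end{align*}
Thus $D(s):=\sum_{n\geq1}f(n)n^{-s}$ is either $Z_I(s)$ or $H_{\gamma_1}(s)$. In the sawtooth case we set $\eta_j:=1$ and omit $\gamma_2$ from the definition of $\MM_j$; then \eqref{eq:sigma-star} gives $\sigma^*=1-1/\tau$.

For $T>0$ and a complex-valued $w\in C_c^\infty(\RR)$, let
\[
F(T,w):=\sum_{n\in\ZZ}f(n)w(n/T),\qquad F_\gamma(T,w):=\sum_{n\in\ZZ}\psi(n\theta-\gamma)w(n/T).
\]
If $w\in C_c^\infty(0,1)$, then $F(e^u,w)=0$ for $u\leq0$, and
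\begin{equation}\label{eq:Laplace}
\int_0^\infty F(e^u,w)e^{-su}\,du=D(s)\int_0^1w(x)x^{s-1}\,dx\qquad(\re s>1).
\end{equation}
The last integral is an entire function of $s$.

\subsection{A formula for the smoothed sums}

We split $\psi$ into a local part and a smooth part, as in Ewald summation \cite{Ewald}. Fix an even function $k\in C_c^\infty(\RR)$ with $k\geq 0$ and $\int k=1$, and put
\[
\rho:=\hat k,\qquad \kappa(y):=\int_{-\infty}^yk(t)\,dt-1_{[0,\infty)}(y).
\]
Then $\rho$ is a Schwartz function with $\rho(0)=1$, while $\kappa$ has compact support and is smooth except for a jump at $0$. Comparing $\psi$ with its convolution with $Hk(H\,\cdot)$ gives, for all $H>0$ and $x\in\RR$,
\begin{equation}\label{eq:split}
\psi(x)=\sum_{p\in\ZZ}\kappa\big(H(x-p)\big)-\sum_{h\neq0}\frac{\rho(h/H)}{2\pi ih}\ee(hx).
\end{equation}

By a {\em grid} we mean a translate $L=\Lambda+z$ of a lattice $\Lambda\subset\RR^2$ of covolume one. It is determined by $\Lambda$ and the character $\chi(v):=\ee(\det(v,z))$ of $\Lambda$. We set $\Psi(L,w):=\Psi_1(L,w)-\Psi_2(L,w)$, where
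\[
\Psi_1(L,w):=\sum_{(x,y)\in L}w(x)\kappa(y),\qquad
\Psi_2(L,w):=\sum_{\substack{v=(X,Y)\in\Lambda\\ X\neq0}}\chi(v)\frac{\rho(X)\hat w(-Y)}{2\pi iX}.
\]
The second sum converges absolutely for all grids that occur below. Let
\[
L_\gamma:=\{(n,n\theta-\gamma-p):n,p\in\ZZ\},\qquad g_T(x,y):=(x/T,Ty).
\]
The character of $L_\gamma$ takes the value $\ee(-h\gamma)$ at $(h,h\theta-p)$. Hence \eqref{eq:split} with $H=T$ and Poisson summation in $n$ yield
\begin{equation}\label{eq:grid-formula}
F_\gamma(T,w)=\Psi(g_TL_\gamma,w).
\end{equation}

\begin{lemma}\label{lem:main-terms}
For $w\in C_c^\infty(\RR)$, $\gamma\in\RR$ and $T\geq1$,
\[
F_\gamma(T,w)=\sum_{j=0}^\infty\frac1{q_j}\int\psi(\delta_jx-q_j\gamma)w(x/T)\,dx+O(1).
\]
The implied constant depends only on bounds for the support of $w$ and for finitely many of its derivatives.
\end{lemma}

\begin{proof}
Denote the $l$th term of the sum by $m_l$. Put $L:=g_TL_\gamma$ and $v_l:=(X_l,Y_l):=(q_l/T,T\delta_l)$, and let $t_l$ be the part of $\Psi_2(L,w)$ that comes from the multiples of $v_l$. Choose $j$ with $q_j\leq T<q_{j+1}$, so that $v_j\in[-1,1]^2$.

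The grid $L$ is a union of progressions of step $v_j$, one on each of the lines $\det(v_j,z)=m-q_j\gamma$, $m\in\ZZ$. Only $O(1)$ of these lines meet the support of $w(x)\kappa(y)$, and this function has variation $O(1)$ on each of them. We may therefore replace the sum along each progression by an integral, and obtain
\begin{align*}
\Psi_1(L,w)&=\frac1{q_j}\int w(x/T)\sum_{m\in\ZZ}\kappa\Big(\frac{T}{q_j}(\delta_jx-q_j\gamma+m)\Big)\,dx+O(1)\\
&=m_j+t_j+O(1).
\end{align*}
The second equality is \eqref{eq:split} with $H=T/q_j$.

Consider next the vectors $v=(X,Y)$ in $\Psi_2(L,w)$ which are not multiples of any $v_l$. By Legendre's criterion for convergents they satisfy $|XY|\geq1/2$, so each of them contributes $O((1+|v|)^{-3})$. If one of them lies in $[-R,R]^2$, where $R\geq1$, then this square contains two independent lattice vectors, and so it contains $O(R^2)$ lattice points by Pick's theorem. These vectors thus contribute $O(1)$ in total. By \eqref{eq:grid-formula},
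\[
F_\gamma(T,w)=m_j-\sum_{l\neq j}t_l+O(1).
\]

If $l>j$, then $X_l>1$, and both $m_l$ and $t_l$ are $O(1/X_l)$. If $l<j$, then $|Y_l|>1/2$, and the Fourier series of $\psi$ gives
\[
m_l+t_l=\sum_{m\neq0}\ee(-mq_l\gamma)\frac{\rho(mX_l)-1}{2\pi imX_l}\,\hat w(-mY_l)\ll\sum_{m\neq0}|\hat w(-mY_l)|\ll\frac1{|Y_l|}.
\]
Both bounds decrease geometrically as $l$ moves away from $j$. Hence $\sum_{l\neq j}|m_l+t_l|\ll1$, and the lemma follows.
\end{proof}

Let $\varphi_j(x)$ denote $\psi(\delta_jx-q_j\gamma_2)-\psi(\delta_jx-q_j\gamma_1)$ in the arc case, and $\psi(\delta_jx-q_j\gamma_1)$ in the sawtooth case. By Lemma \ref{lem:main-terms}, for $T\geq 1$,
\begin{equation}\label{eq:F-main}
F(T,w)=\sum_{j=0}^\infty M_j(T)+O(1),\qquad M_j(T):=\frac1{q_j}\int\varphi_j(x)w(x/T)\,dx.
\end{equation}
The function $\varphi_j$ has period $Q_j$ and mean zero, and its jumps in $[q_j,Q_j]$ occur at marks. In the arc case we have, almost everywhere,
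\begin{equation}\label{eq:phi-shape}
\varphi_j=\pm(1_{U_j}-\eta_j),
\end{equation}
where $U_j$ is the union of the translates by $Q_j\ZZ$ of an interval of length $\eta_jQ_j\leq Q_j/2$. The largest amplitude of index $j$ is
\[
B_j:=A(j,Q_j)=\eta_jQ_j/q_j.
\]

\begin{lemma}\label{lem:bounds}
Let $w\in C_c^\infty(0,\infty)$ and $T\geq1$. The following estimates hold, with constants depending only on $w$:
\begin{enumerate}[(i)]
\item $M_j(T)\ll T/q_j$;
\item $M_j(T)\ll B_j\min\{1,(Q_j/T)^2\}$;
\item if $\int w=0$, then for every set $\mathcal J$ of indices,
\[
\sum_{j\in\mathcal J}|M_j(T)|\ll1+\sum_{j\in\mathcal J}\sum_{x\in\MM_j}A(j,x)\min\Big\{\frac Tx,\frac xT\Big\}^2.
\]
\end{enumerate}
In particular, if $(B_j)$ is bounded, then $F(T,w)$ is a bounded function of $T$.
\end{lemma}

\begin{proof}
Statement (i) is trivial. The integral of $|\varphi_j|/q_j$ over a period is $O(B_j)$, so the $r$th periodic primitive of mean zero of $\varphi_j/q_j$ is $O(B_jQ_j^{r-1})$. Integrating by parts once or three times gives (ii).

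For (iii), let $w$ be supported in $[1/C,C]$. By (i), the indices with $q_j>T/C$ contribute $O(1)$. If $Q_j\leq CT$, then (ii) bounds $M_j(T)$ by the term belonging to the mark $Q_j$. In the remaining case, $[T/C,CT]\subset[q_j,Q_j]$. If the smaller interval contains a mark $x\in\MM_j$, then $x\asymp T$, and $M_j(T)\ll A(j,x)$ by (i) and (ii). If not, then $\varphi_j$ is constant on it in the arc case, so $M_j(T)=0$. In the sawtooth case it is linear with slope $\delta_j$, so $M_j(T)\ll B_j(T/Q_j)^2$.

The last assertion follows from \eqref{eq:F-main}, using (i) for $q_j>T$ and (ii) for $q_j\leq T$.
\end{proof}

\subsection{Convergence}

\begin{proposition}\label{prop:convergence}
For every $\sigma>\sigma^*$ we have $\sum_{n=1}^Nf(n)\ll N^\sigma$. Consequently, $D(s)$ converges for $\re s>\sigma^*$, and $F(T,w)\ll T^\sigma$ for $T\geq 1$ and $w\in C_c^\infty(0,\infty)$.
\end{proposition}

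\begin{proof}
Let $b$ be a smooth function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. On the integers, $b(x)-b(x-N)$ is the indicator function of $[1,N]$. Choose $r$ with $N\leq2^r<2N$, write
\[
b(x)=\sum_{l=0}^{r-1}\big(b(x/2^l)-b(x/2^{l+1})\big)+b(x/2^r),
\]
and do the same for $b(x-N)$. Lemma \ref{lem:main-terms} applies uniformly to each of the $2r$ dyadic pieces, because a translation by $N$ only changes $\gamma$. It applies also to $b(x/2^r)-b((x-N)/2^r)$. As $\sum1/q_j<\infty$, we get
\begin{equation}\label{eq:sharp}
\sum_{n=1}^Nf(n)=\sum_{j=0}^\infty\frac1{q_j}\int_0^N\varphi_j(x)\,dx+O(\log2N).
\end{equation}

We may assume $\sigma^*<\sigma<1$; then $A(j,x)\ll x^\sigma$ for all marks. The terms of \eqref{eq:sharp} with $q_j>N$ add up to $O(1)$, and there are $O(\log2N)$ others. Since $\sigma$ is arbitrary, it is enough to show that each of these is $O(N^\sigma)$.

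If $Q_j\leq N$, then the $j$th term is $O(B_j)$, and $B_j\ll Q_j^\sigma\leq N^\sigma$. Suppose $N<Q_j$. Then $\eta_jN/q_j=B_jN/Q_j\ll N^\sigma$, which settles the sawtooth case. In the arc case, by \eqref{eq:phi-shape}, it remains to consider the components of $U_j$ that meet $[0,N]$, of which there are at most two. Take one of them, let $\lambda$ be the length of its intersection with $[0,N]$, and let $x$ be the minimum of $Q_j$ and its right endpoint. Then
\[
\lambda\leq\min\{x,N,\eta_jQ_j\}\qquad\mbox{and}\qquad x\leq N+\eta_jQ_j.
\]
If $x<q_j$, then $\lambda/q_j<1$. Otherwise $x\in\MM_j$, and considering the cases $x\leq2N$ and $x>2N$ separately we find
\[
\lambda/q_j\leq2A(j,x)\min\{1,N/x\}\ll N^\sigma.
\]
This proves the first assertion. The others follow by partial summation.
\end{proof}

\section{Proof of continuation in the quadratic case}\label{sec:quadratic}

For $\gamma=0$ the result of this section goes back to Hecke \cite{Hecke}. We derive the general case from a lemma that is also needed later. Call a grid {\em admissible} if there is $c>0$ such that $|XY|\geq c$ for all non-zero vectors $(X,Y)$ of its lattice. The grids $g_RL$, $R>0$, are then admissible with the same $c$, so the distance between their points is bounded below uniformly in $R$. By a {\em shear} we mean a map
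\begin{equation}\label{eq:shear}
(x,y)\mapsto(x+ry+r',y),\qquad r,r'\in\RR.
\end{equation}
It sends the lattice vector $v=(X,Y)$ to $v'=(X+rY,Y)$, and the character $\chi$ to the character $\chi'(v')=\chi(v)\ee(-r'Y)$.

\begin{lemma}\label{lem:shear}
Let $L'$ be the image of an admissible grid $L$ under \eqref{eq:shear}. Assume that $|XY|$ is bounded below on the vectors $(X,Y)$ of the lattice of $L'$ with $X\neq0$. Then for every $w\in C_c^\infty(\RR)$ and $K\geq1$,
\[
\Psi(g_RL',w)=\sum_{k=0}^{K-1}R^{-k}P_k(g_RL)+O(R^{-K})\qquad\mbox{as }R\to\infty.
\]
Here $P_k(g_RL)$ is bounded, it depends on $R$ only through the grid $g_RL$, and $P_0(g_RL)=\Psi(g_RL,w)$.
\end{lemma}

\begin{proof}
Put $t=1/R$. The grid $g_RL'$ is the image of $g_RL$ under the shear with parameters $rt^2$ and $r't$. In terms of the points $(x,y)$ and the lattice vectors $v=(X,Y)$ of $g_RL$, the summands of $\Psi_1(g_RL',w)$ and $\Psi_2(g_RL',w)$ are
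\[
w(x+rt^2y+r't)\kappa(y)\qquad\mbox{and}\qquad
\chi(v)\ee(-r'tY)\frac{\rho(X+rt^2Y)\hat w(-Y)}{2\pi i(X+rt^2Y)}.
\]
Regard these as functions of $t$, and define $P_k(g_RL)$ by summing their $k$th Taylor coefficients at $t=0$.

There are $O(1)$ summands of the first kind, and Taylor's theorem applies to them uniformly. For the second kind, recall that $1/|X|\leq|Y|/c$. If $|Y|\leq\sqrt R$ and $R$ is large, then $|rt^2Y|\leq|X|/2$ for all $t\in[0,1/R]$. On this interval each derivative of the summand is therefore $O((1+|v|)^{-n})$ for every $n$, and Taylor's theorem applies again. If $|Y|>\sqrt R$, then the same bound holds for the Taylor coefficients, and also, by the hypothesis on $L'$, for the summand at $t=1/R$ whenever it is present. So these vectors contribute $O(R^{-K})$ to both sides.
\end{proof}

\begin{proposition}\label{prop:quadratic}
If $\theta$ is quadratic and $\gamma\in\QQ(\theta)$, then $H_\gamma$ extends meromorphically to $\CC$.
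\end{proposition}

\begin{proof}
Let $y\mapsto\bar y$ denote conjugation in $\QQ(\theta)$, and put $\mathfrak a:=\ZZ+\theta\ZZ$ and $r:=1/(\theta-\bar\theta)$. If $y=n\theta-\gamma-p$, then $n=-r\bar y+ry+r(\gamma-\bar\gamma)$. Hence $L_\gamma$ is the image under a shear of the admissible grid
\[
L:=\{(-r\bar y,y):y\in\mathfrak a-\gamma\}.
\]
Lemma \ref{lem:shear} applies, as $\theta$ is badly approximable. There is a unit $\eps>1$ of norm one such that $\eps\mathfrak a=\mathfrak a$ and $\eps\gamma-\gamma\in\mathfrak a$, and then $g_\eps L=L$. By \eqref{eq:grid-formula}, for every $K$,
\[
F_\gamma(e^u,w)=\sum_{k=0}^{K-1}e^{-ku}\Pi_k(u)+O(e^{-Ku})\qquad(u\geq0),
\]
where the $\Pi_k$ are bounded and have period $\log\eps$. The Laplace transform of each term of the sum is meromorphic in $\CC$, and that of the error is holomorphic for $\re s>-K$. Now take a non-zero $w\geq0$ in \eqref{eq:Laplace} and let $K\to\infty$.
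\end{proof}

\section{Proof of non-continuation}\label{sec:boundary}

This section is devoted to the following statement.

\begin{proposition}\label{prop:boundary}
In the arc case, assume that $\beta\notin\ZZ+\theta\ZZ$. If the line $\re s=\sigma^*$ is not a natural boundary of $D$, then $\theta$ is quadratic and $\QQ(\theta)$ contains $\gamma_1$ and, in the arc case, $\gamma_2$.
\end{proposition}

Since poles are isolated, we may and do assume throughout the section that there is a bounded open interval $J\neq\emptyset$ such that $D$ extends holomorphically to a neighborhood of the segment $\sigma^*+i\overline J$. Say that a bounded continuous function $E$ on $\RR$ {\em omits} $J$ if
\[
\int E(v)K_b(v)\,dv=0\quad\mbox{for all }b\in C_c^\infty(J),\qquad\mbox{where } K_b(v):=\int b(t)e^{-itv}\,dt.
\]
The next two lemmas are the form of the method of right limits that we need.

\begin{lemma}\label{lem:right-limit}
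Let $G$ be a continuous function that vanishes on $(-\infty,0]$ and satisfies $G(u)\ll e^{\sigma u}$ for each $\sigma>\sigma^*$. Assume that its Laplace transform $\Phi$ extends holomorphically to a neighborhood of $\sigma^*+i\overline J$. Let $\sigma_n\geq\sigma^*$, $\sigma_n\to\sigma^*$, $u_n\to\infty$ and $m_n\geq1$. If the functions
\[
E_n(v):=m_n^{-1}e^{-\sigma_n(u_n+v)}G(u_n+v)
\]
are uniformly bounded and converge pointwise to a continuous function $E$, then $E$ omits $J$.
\end{lemma}

\begin{proof}
We have
\[
\int E_n(v)K_b(v)\,dv=m_n^{-1}\int b(t)e^{itu_n}\Phi(\sigma_n+it)\,dt.
\]
This is Fubini's theorem if $\sigma_n>\sigma^*$, and it follows by dominated convergence if $\sigma_n=\sigma^*$. An integration by parts shows that the right side is $O(1/u_n)$, while the left side tends to $\int EK_b$.
\end{proof}

By \eqref{eq:Laplace} and Proposition \ref{prop:convergence}, the hypotheses on $G$ hold for $G(u)=F(e^u,w)$ whenever $w\in C_c^\infty(0,1)$.

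\begin{lemma}\label{lem:uniqueness}
If $E$ omits $J$, and $E(v)\ll e^{-c|v|}$ on a half-line for some $c>0$, then $E=0$.
\end{lemma}

\begin{proof}
Suppose the half-line is $v\geq0$; the other case is symmetric. Take a non-zero $b\in C_c^\infty(J)$. The function $\int E(v)K_b(v)e^{-izv}\,dv$ is continuous for $0\leq\im z<c$ and holomorphic in the interior of this strip. It vanishes for small real $z$, because small translates of $b$ are still supported in $J$. By Schwarz reflection it vanishes identically, so $EK_b=0$. The zeros of the entire function $K_b$ are isolated, and hence $E=0$.
\end{proof}

\subsection{The case of unbounded amplitudes}

\begin{lemma}\label{lem:bounded-amplitudes}
The sequence $(B_j)$ is bounded. In particular, $\sigma^*=0$.
\end{lemma}

\begin{proof}
Suppose not. We first construct a slowly varying weight $W$ such that the numbers
\begin{equation}\label{eq:weighted}
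W(\log x)\,x^{-\sigma}A(j,x),\qquad j\geq0,\ x\in\MM_j,
\end{equation}
are unbounded for $\sigma=\sigma^*$. (Such multipliers are a classical tool for gap theorems; see \cite{Cramer}.) If $\sigma^*=0$, take $W=1$. If $\sigma^*>0$, choose marks $e^{y_l}\to\infty$ with amplitudes $A_l=e^{(\sigma^*+o(1))y_l}$. Passing to a subsequence, we can find integers $1\leq n_1<n_2<\cdots$ with $n_l=o(y_l)$ and $e^{n_l-\sigma^*y_l}A_l\to\infty$. Put
\[
W(u):=1+\sum_{l=1}^\infty(eu/y_l)^{n_l}=:\sum_{n=0}^\infty c_nu^n.
\]
Then $W(y_l)\geq e^{n_l}$, as required, and $(n!\,c_n)^{1/n}\to0$, so $\log W(u)=o(u)$. As the $c_n$ are non-negative, $uW'(u)/W(u)$ is non-decreasing for $u>0$, and hence at most $\log W(eu)$. It follows that $W'(u)/W(u)\to0$, and in particular
\begin{equation}\label{eq:W-slow}
W(u)/W(u')\ll e^{|u-u'|/4}\qquad(u,u'\geq0).
\end{equation}

Let $w\in C_c^\infty(0,1)$ with $\int w=0$, and let $\Phi$ be the function \eqref{eq:Laplace}. The Laplace transform of $G(u):=W(u)F(e^u,w)$ is $\sum(-1)^nc_n\Phi^{(n)}$. By Cauchy's estimates this series converges locally uniformly wherever $\Phi$ is holomorphic. So $G$ satisfies the hypotheses of Lemma \ref{lem:right-limit}.

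\medskip
For $\sigma^*<\sigma\leq5/4$, the numbers \eqref{eq:weighted} tend to zero as $j\to\infty$. Let $m$ be their maximum, attained at the mark $x\in\MM_j$, and put $A:=A(j,x)$. These quantities depend on $\sigma$ but not on $w$, and all limits below are taken as $\sigma\downarrow\sigma^*$. We have $m\to\infty$, so $j\to\infty$ and $x\to\infty$. Moreover $A=mx^\sigma/W(\log x)\to\infty$. Consider
\[
E_\sigma(v):=m^{-1}(xe^v)^{-\sigma}G(\log x+v)=\frac{W(\log x+v)}{W(\log x)}\,e^{-\sigma v}\,\frac{F(xe^v,w)}{A}.
\]

These functions are uniformly bounded. Indeed, for $T\geq 1$ and any mark $x'\in\MM_l$, the maximality of $m$ and \eqref{eq:W-slow} give
\[
W(\log T)T^{-\sigma}A(l,x')\min\Big\{\frac T{x'},\frac{x'}T\Big\}^2\ll m\min\Big\{\frac T{x'},\frac{x'}T\Big\}^{1/2}.
\]
Since $\MM_l\subset[q_l,2q_{l+1}]$, every interval $[X,2X]$ contains $O(1)$ marks. Also $W(\log T)T^{-\sigma}\ll1$. The claim now follows from \eqref{eq:F-main} and Lemma \ref{lem:bounds}(iii).

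Next, fix $v$ and put $T=xe^v$. We show that only the $j$th term of \eqref{eq:F-main} matters. By Lemma \ref{lem:bounds}(i), the terms of index $l>j$ add up to $O(T/q_{j+1})=O(1)$. A mark $x'$ of index $l<j$ satisfies $x'<2q_j\leq2x/A$, and its amplitude is $O(A(x/x')^{1/4})$ by maximality and \eqref{eq:W-slow}. By Lemma \ref{lem:bounds}(iii), the terms of index $l<j$ therefore add up to $o(A)$. Setting $P:=Q_j/x\geq1$ and $\lambda:=\eta_jP$, we conclude that
\begin{equation}\label{eq:one-term}
\frac{F(xe^v,w)}{A}=\int\max\{1,1/\lambda\}\,\varphi_j(xy)\,w(ye^{-v})\,dy+o(1).
\end{equation}

The function $y\mapsto\varphi_j(xy)$ has period $P$, and as $x$ is a mark, either $P=1$ or this function jumps at $y=1$. Since $\int w=0$, we may add a constant to it. In the arc case we can thus replace it by $\pm1_{V+P\ZZ}$, where $V$ is an interval of length $\lambda\leq P/2$, with an endpoint at $1$ if $P>1$ and an endpoint in $[0,1]$ if $P=1$. Pass to a sequence of values of $\sigma$ along which the sign is constant and $P$, $\lambda$ and the endpoints of $V$ converge, infinite limits being allowed. The integral in \eqref{eq:one-term} then tends to $\int w(ye^{-v})\,d\mu(y)$, where $\mu$ is as follows. If $\lambda\to0$, then $\pm\mu$ is a unit point mass at $1$ or a periodic sum of unit point masses. Otherwise $\mu$ has as its density a step function with a discrete set of jumps, which is not constant on $(0,\infty)$. In the sawtooth case $\lambda\geq 1$, and along a suitable sequence we obtain in the same way a measure $\mu$ whose density is a sawtooth function or a single step at $1$.

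In all cases, $\mu$ is not a multiple of Lebesgue measure on $(0,\infty)$, and it has an affine density on some interval $(0,y_0)$. By Lemma \ref{lem:right-limit}, the function
\[
E(v):=\lim E_\sigma(v)=e^{-\sigma^*v}\int w(ye^{-v})\,d\mu(y)
\]
omits $J$. As $\int w=0$, we have $E(v)\ll e^{(2-\sigma^*)v}$ for $v\to-\infty$, so $E=0$ by Lemma \ref{lem:uniqueness}. Since $w$ was arbitrary, $\mu$ annihilates every function of mean zero in $C_c^\infty(0,\infty)$. It is therefore a multiple of Lebesgue measure there, which is a contradiction.
\end{proof}

From now on we know, by Lemma \ref{lem:bounds}, that $F(T,w)$ is bounded in $T$ for every $w\in C_c^\infty(0,\infty)$.

\subsection{The case of cancellation between the endpoints}

In the sawtooth case $B_j>a_{j+1}$, so Lemma \ref{lem:bounded-amplitudes} already shows that $\theta$ is badly approximable. In the arc case a large partial quotient may be offset by a small value of $\eta_j$. The arc is then close to a bounded remainder set, and we make use of the fact that the number of visits to the short arc by which they differ is an integer.

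\begin{lemma}\label{lem:cancellation}
In the arc case, there is no infinite set of indices $j$ for which one can find $N=N_j\in\ZZ$ and $\ell=\ell_j\in\RR$ with
\begin{equation}\label{eq:N-ell}
\beta\equiv N\theta+\ell\pmod1,\qquad |N|\leq q_j/2,\qquad \ell Q_j=O(1),
\end{equation}
such that either $Q_j/q_j\to\infty$ or $|N|/q_j+|\ell|Q_j\to0$.
\end{lemma}

\begin{proof}
Suppose there is such a set; we pass to subsets of it without further comment. Since $\beta\notin\ZZ+\theta\ZZ$, we have $\ell\neq0$. We may assume that $\ell$ and $\delta_j$ have constant signs, that $N/q_j\to\alpha\in[-\frac12,\frac12]$, and that $\ell Q_j$ converges. Put $R:=1/|\ell|$ if both limits are zero, and $R:=Q_j$ otherwise. Let $\lambda:=\lim\ell R$. In both cases,
\begin{equation}\label{eq:R-facts}
R/q_j\to\infty,\qquad N/q_{j+1}\to0,\qquad(\alpha,\lambda)\neq(0,0).
\end{equation}

Since $\gamma_2\equiv\gamma_1+N\theta+\ell$, there is a half-open arc $I'$ of length $|\ell|$ such that
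\[
f(n)=\sgn(\ell)1_{I'}(n\theta)-\ell+\big[\psi((n-N)\theta-\gamma_1)-\psi(n\theta-\gamma_1)\big].
\]
Fix $w\in C_c^\infty(0,\infty)$. The expression in brackets contributes $(N/R)F_{\gamma_1}(R,w_1)$ to $F(R,w)$, where $w_1(y):=\int_0^1w'(y+tN/R)\,dt$. By Lemma \ref{lem:main-terms}, this equals $\sum_lC_l+O(|N|/R)$, with
\begin{align*}
C_l&:=\frac N{q_l}\int\psi(R\delta_ly-q_l\gamma_1)w_1(y)\,dy\\
&\phantom{:}=\frac1{q_l}\int\big[\psi\big(\delta_lx-q_l(\gamma_1+N\theta)\big)-\psi(\delta_lx-q_l\gamma_1)\big]w(x/R)\,dx.
\end{align*}
The first expression shows that $\sum_{l>j}|C_l|\ll|N|/q_{j+1}\to0$. For $l<j$ we use the second, and apply Lemma \ref{lem:bounds}(ii) with the endpoints $\gamma_1$ and $\gamma_1+N\theta$. The role of $B_l$ is played by
\[
\|q_lN\theta\|Q_l/q_l\leq B_l+|\ell|Q_l\ll1,
\]
so $\sum_{l<j}|C_l|\ll(q_j/R)^2\to0$. Let $\nu_j$ be the counting measure of the set $\{n/R:n\geq1,\ n\theta\in I'\}$. We have shown that
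\begin{equation}\label{eq:counting}
F(R,w)=\pm\int w\,d\nu_j-\lambda\int w(y)\,dy+\alpha\int\psi(R\delta_jy-q_j\gamma_1)w'(y)\,dy+o(1).
\end{equation}

The left side is bounded. Taking $w\geq0$, we see that the $\nu_j$ are uniformly bounded on compact subsets of $(0,\infty)$. So we may assume that they converge vaguely on $(0,\infty)$ to a locally finite sum $\nu$ of point masses with integer weights. By the three gap theorem \cite{Slater}, the differences between successive integers $n$ with $n\theta\in I'$ take at most three values for each $j$. The distances between successive atoms of $\nu$ then take at most three values too, and hence the atoms do not accumulate at $0$.

If $\alpha\neq0$, then $R\delta_j=\pm1$, and we may assume that $q_j\gamma_1$ converges modulo $1$. Integrating by parts in \eqref{eq:counting}, we find in all cases that $F(R,w)\to\int w\,d\mu$ for every $w\in C_c^\infty(0,\infty)$, where
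\[
d\mu=\pm d\nu+\alpha'\,d\nu'-(\lambda+\alpha')\,dy.
\]
Here $\alpha'=\pm\alpha$, and $\nu'$ is the counting measure of a translate of $\ZZ$. If $\alpha\neq0$, then $\mu$ has atoms of non-integer mass. If $\alpha=0$, then its absolutely continuous part is non-zero by \eqref{eq:R-facts}. So $\mu\neq0$ on $(0,\infty)$.

On the other hand, let $w\in C_c^\infty(0,1)$. By Lemma \ref{lem:right-limit}, the function
\[
E(v):=\lim F(Re^v,w)=\int w(ye^{-v})\,d\mu(y)
\]
omits $J$. As $\mu$ is a multiple of Lebesgue measure on some interval $(0,y_0)$, we have $E(v)\ll e^v$ for $v\to-\infty$. Lemma \ref{lem:uniqueness} gives $E=0$ for every such $w$, and so $\mu=0$ on $(0,\infty)$. This contradiction proves the lemma.
\end{proof}

\begin{corollary}\label{cor:bad}
The partial quotients of $\theta$ are bounded.
\end{corollary}

\begin{proof}
Only the arc case remains. Let $n$ be an integer nearest to $q_j\beta$, choose $N$ with $|N|\leq q_j/2$ and $Np_j\equiv n\pmod{q_j}$, and put $\ell:=(q_j\beta-n-N\delta_j)/q_j$. Then $\beta\equiv N\theta+\ell$ and $|\ell|Q_j\leq B_j+\frac12$. So \eqref{eq:N-ell} can be satisfied for all $j$, and Lemma \ref{lem:cancellation} shows that $Q_j/q_j$ is bounded.
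\end{proof}

\subsection{The badly approximable case}

Let $a:=\max_ja_j$. Put $t_j:=(q_j\gamma_1,q_j\gamma_2)\in(\RR/\ZZ)^2$ in the arc case, and $t_j:=q_j\gamma_1\in\RR/\ZZ$ in the sawtooth case. Let $\Omega$ be the set of all two-sided sequences
\[
\omega=(\eps_l,b_l,u_l)_{l\in\ZZ}=\lim_{n\to\infty}\big((-1)^{j_n+l},a_{j_n+l},t_{j_n+l}\big)_{l\in\ZZ}
\]
that arise as coordinatewise limits with $j_n\to\infty$. This set is non-empty, compact and invariant under the shift in both directions, and its points satisfy
\begin{equation}\label{eq:recurrence}
u_{l+1}=b_{l+1}u_l+u_{l-1}.
\end{equation}
Say that $\omega,\omega'\in\Omega$ are {\em close at} $l$ if $\eps_l=\eps_l'$, $b_l=b_l'$, and each coordinate of $u_l-u_l'$ has distance at most $1/(a+3)$ from $0$. The first half of the next proof is the standard construction of asymptotic pairs in expansive systems; see \cite{BW}.

\begin{lemma}\label{lem:pair}
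If no two distinct points of $\Omega$ are close at every $l\geq1$, then the conclusion of Proposition \ref{prop:boundary} holds.
\end{lemma}

\begin{proof}
By compactness there is an $n$ such that any two points which are close at $1,\dots,n$ are close at $0$. By induction they are then close at every $l\leq n$. Partition $\Omega$ into finitely many classes, say $C$, so that any two points of the same class are close at $1,\dots,n$. Suppose $\Omega$ has $C+1$ distinct points. For each $m$, two of them fall into the same class after $m$ shifts, and these two are close at every $l\leq m+n$. Some pair occurs for infinitely many $m$, contrary to the hypothesis. So $\Omega$ is finite.

It follows that all points of $\Omega$ have a common period $p$. Hence $a_{j+p}=a_j$ for large $j$, so $\theta$ is quadratic, and $t_{j+p}-t_j\to0$. Let $\gamma$ be $\gamma_1$ or, in the arc case, $\gamma_2$. There are integers $n_j$ such that
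\begin{equation}\label{eq:to-zero}
(q_{j+p}-q_j)\gamma-n_j\to0.
\end{equation}
For large $j$, the sequence $q_{j+p}-q_j$ satisfies the recurrence $z_{j+1}=a_{j+1}z_j+z_{j-1}$. So does $n_j$, by \eqref{eq:to-zero} and integrality. Both sequences are therefore eventually integer combinations of $q_j$ and $p_j$. After division by $q_j$ they converge to elements of $\ZZ+\theta\ZZ$, and the first limit is positive since $q_{j+1}/q_j\geq1+1/(a+1)$ for $j\geq 1$. Dividing \eqref{eq:to-zero} by $q_j$, we obtain $\gamma\in\QQ(\theta)$.
\end{proof}

We now attach grids to a point $\omega\in\Omega$, obtained along a sequence $(j_n)$. Put $T_n:=Q_{j_n}$. Recall that
\begin{gather*}
\delta_{j+1}/\delta_j=-[0;a_{j+2},a_{j+3},\dots],\qquad q_{j+1}/q_j=[a_{j+1};a_j,\dots,a_1],\\
q_{j+1}\delta_j-q_j\delta_{j+1}=(-1)^j.
\end{gather*}
Hence for each $l$ the vectors $g_{T_n}(q_{j_n+l},\delta_{j_n+l})$ converge to a vector $v_l=(X_l,Y_l)$. These vectors satisfy the recurrence \eqref{eq:recurrence}, and any two consecutive ones generate the same lattice $\Lambda$. The sequence $(Y_l)$ is the only real solution of \eqref{eq:recurrence} which is bounded as $l\to+\infty$ and has $Y_0=\eps_0$. Moreover,
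\begin{equation}\label{eq:past}
X_1/X_0=[b_1;b_0,b_{-1},\dots],\qquad\det(v_1,v_0)=\eps_0.
\end{equation}

Let $k$ range over $\{1,2\}$ in the arc case, and let $k=1$ in the sawtooth case. The grids $g_{T_n}L_{\gamma_k}$ converge to the grid $L_k$ with lattice $\Lambda$ and character $\chi_k(v_l)=\ee(-u_{l,k})$, where $u_{l,k}$ is the $k$th coordinate of $u_l$. As $\theta$ is badly approximable, there is $c>0$ with $|h|\,|h\theta-p|\geq c$ for all integers $h\neq0$ and $p$. Hence $L_k$ is admissible. In particular it has at most one point $(x_k,0)$ on the horizontal axis. After passing to a subsequence, we have for all $R>0$ and $w\in C_c^\infty(0,1)$,
\begin{equation}\label{eq:grid-limit}
\lim_{n\to\infty}F_{\gamma_k}(RT_n,w)=\Psi(g_RL_k,w)+d_kw(x_k/R),
\end{equation}
where $d_k\in\{0,1\}$, and the last term is absent if there is no such point. Indeed, in \eqref{eq:grid-formula} the sum $\Psi_2$ passes to the limit by dominated convergence, since $1/|X|\leq|Y|/c$, and the last term accounts for the jump of $\kappa$ in $\Psi_1$.

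The next lemma shows how to recover a grid from the sums \eqref{eq:grid-limit}.

\begin{lemma}\label{lem:recover}
Let $L$ be an admissible grid with character $\chi$, and let $v_*=(X_*,Y_*)$ be a non-zero vector of its lattice. Let $w\in C_c^\infty(0,1)$ with $\int w=1$, and put $w_R(x):=R^{-1}w(x)\ee(-RY_*x)$. Then
\[
\lim_{R\to\infty}\Psi(g_RL,w_R)=-\frac{\chi(v_*)}{2\pi iX_*}.
\]
\end{lemma}

\begin{proof}
Clearly $\Psi_1(g_RL,w_R)\ll1/R$. Summing over the lattice of $L$, we have
\[
\Psi_2(g_RL,w_R)=\sum_{v=(X,Y)\neq0}\chi(v)\frac{\rho(X/R)\,\hat w(R(Y_*-Y))}{2\pi iX}.
\]
The term $v=v_*$ tends to $\chi(v_*)/(2\pi iX_*)$. The numerators are the values of a fixed Schwartz function on a translate of the lattice of $g_RL$, whose points are uniformly separated, so their absolute values have a bounded sum. If $v\neq v_*$ and $R|Y-Y_*|\leq\sqrt R$, then $|X-X_*|\geq c\sqrt R$, and these terms contribute $O(R^{-1/2})$. For the remaining terms $1/|X|\leq|Y|/c\ll R|Y-Y_*|$, and they contribute $o(1)$ by the rapid decay of $\hat w$.
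\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:boundary}]
We first observe that in the arc case $\chi_1\neq\chi_2$ for every $\omega\in\Omega$. Otherwise the grids $g_{T_n}L_\beta$ would converge to $\Lambda$, and so they would contain points $(N/T_n,T_n(N\theta-\beta-p))$ tending to $0$. Since $T_n=Q_{j_n}\asymp q_{j_n}$, this is excluded by Lemma \ref{lem:cancellation}.

By Lemma \ref{lem:pair}, it suffices to show that two points $\omega,\omega'\in\Omega$ which are close at every $l\geq1$ are equal. We denote the objects attached to $\omega'$ by primes. We have $Y_l'=Y_l$ for $l\geq0$. By \eqref{eq:past}, the linear map $v\mapsto v'$ which sends $v_0,v_1$ to $v_0',v_1'$ has determinant one, so it is of the form $(X,Y)\mapsto(X+rY,Y)$. It sends $v_l$ to $v_l'$ for all $l\geq0$. For $l\geq1$, represent $u_{l,k}'-u_{l,k}$ by a real number $z_l$ with $|z_l|\leq1/(a+3)$. For $l\geq2$, the number $z_{l+1}-b_{l+1}z_l-z_{l-1}$ is an integer of absolute value less than one. So $(z_l)$ is a bounded real solution of \eqref{eq:recurrence}, and $z_l=r_kY_l$ for some $r_k\in\RR$. This means that $\chi_k'(v')=\chi_k(v)\ee(-r_kY)$ for all $v=(X,Y)\in\Lambda$; in other words, $L_k'$ is the image of $L_k$ under a shear.

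Let $w\in C_c^\infty(0,1)$ and
\[
E(u):=\lim_{n\to\infty}F(e^uT_n',w)-\lim_{n\to\infty}F(e^uT_n,w).
\]
The function $F(e^u,w)$ is bounded, and so is its derivative $F(e^u,-xw')$. Hence both limits are bounded and continuous, and $E$ omits $J$ by Lemma \ref{lem:right-limit}. By \eqref{eq:grid-limit} and Lemma \ref{lem:shear} with $K=1$, we have $E(u)\ll e^{-u}$ as $u\to+\infty$. Lemma \ref{lem:uniqueness} now gives $E=0$.

Apply this with the test function $w_R$ of Lemma \ref{lem:recover} at $u=\log R$, and let $R\to\infty$. The last term of \eqref{eq:grid-limit} is $O(1/R)$. In the arc case we obtain, for every non-zero $v=(X,Y)\in\Lambda$,
\begin{equation}\label{eq:characters}
(1+rY/X)\big(\chi_2(v)-\chi_1(v)\big)=\chi_2'(v')-\chi_1'(v').
\end{equation}
Let $\Lambda^*:=\{v\in\Lambda:\chi_1(v)\neq\chi_2(v)\}$. This set is the complement of a proper subgroup, so it generates $\Lambda$. Fix $v\in\Lambda^*$ and apply \eqref{eq:characters} to $v,2v,3v,\dots$. Since geometric sequences with distinct ratios are linearly independent, we get $1+rY/X=\pm1$, and in the case of the plus sign also $\chi_k'(v')=\chi_k(v)$ for $k=1,2$. If $r\neq0$, then the minus sign would hold for all $v\in\Lambda^*$, and $\Lambda^*$ would lie on a line through the origin. Hence $r=0$, and $\chi_k'=\chi_k$ on $\Lambda^*$ and therefore on $\Lambda$. In the sawtooth case, \eqref{eq:characters} is replaced by $(1+rY/X)\chi_1(v)=\chi_1'(v')$, and the same conclusion follows on taking absolute values.

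Thus $v_0'=v_0$ and $v_1'=v_1$. By \eqref{eq:past}, $b_l'=b_l$ for all $l$. Then $v_l'=v_l$ and $u_l'=u_l$ for all $l$, and so $\omega'=\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sawtooth} and of Theorem \ref{thm:line}(i)]
Proposition \ref{prop:quadratic} is the first statement of Theorem \ref{thm:sawtooth}. In the remaining cases, $D$ converges for $\re s>\sigma^*$ by Proposition \ref{prop:convergence}, and the line $\re s=\sigma^*$ is a natural boundary by Proposition \ref{prop:boundary}. It is therefore also the line of convergence.
\end{proof}

\section{Bounded remainder sets}\label{sec:bounded-remainder}

When $\beta\in\ZZ+\theta\ZZ$, the series $Z_I$ can be expressed through $H_{\gamma_1}$ by a binomial expansion, as was done for $\gamma_1=0$ in \cite{Sourmelidis}.

\begin{proof}[Proof of Theorem \ref{thm:line}(ii)]
Write $\beta\equiv N\theta\pmod1$; then $N\neq0$. Let $\widetilde H(s)$ be the sum of the terms of $H_{\gamma_1}(s)$ with $n>2|N|$. For $\re s>1$, the function $Z_I(s)$ differs by an entire function from
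\[
\sum_{n>2|N|}\psi(n\theta-\gamma_1)\big((n+N)^{-s}-n^{-s}\big)=\sum_{k=1}^\infty\binom{-s}{k}N^k\widetilde H(s+k).
\]
The terms with $k\geq2$ are holomorphic for $\re s>-1-1/\tau$. Their sum converges locally uniformly there, since $N^k\widetilde H(s+k)\ll2^{-k}$ on compact sets and the binomial coefficients grow polynomially in $k$. Hence
\[
Z_I(s)+NsH_{\gamma_1}(s+1)
\]
extends holomorphically to $\re s>-1-1/\tau$. As $\beta\in\QQ(\theta)$ and $(\theta,I)$ is not quadratic, either $\theta$ is not quadratic or $\gamma_1\notin\QQ(\theta)$. By Theorem \ref{thm:sawtooth}, the line $\re s=-1/\tau$ is a natural boundary of $H_{\gamma_1}(s+1)$, and hence of $Z_I(s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and of Corollaries \ref{cor:Kesten} and \ref{cor:Beatty}]
The quadratic case of Theorem \ref{thm:main} follows from \eqref{eq:H-def} and Proposition \ref{prop:quadratic}, and the other cases from Theorem \ref{thm:line}. Corollary \ref{cor:Kesten} follows from Theorem \ref{thm:line} and the description of bounded remainder sets in the introduction, because $-1/\tau<0\leq\sigma^*$ when $\tau<\infty$.

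Finally, an integer $m$ has the form $\lfloor n\alpha+\xi\rfloor$ with $n\in\ZZ$ if and only if $m\theta\in((\xi-1)\theta,\xi\theta]$ modulo $1$. The series in Corollary \ref{cor:Beatty} therefore differs in only finitely many terms from $\zeta_I$, where $I=[(\xi-1)\theta,\xi\theta)$. This arc has length $\theta$, and $(\theta,I)$ is quadratic if and only if $\alpha$ is quadratic and $\xi\in\QQ(\alpha)$. It remains to apply Theorem \ref{thm:main} and Theorem \ref{thm:line}(ii).
\end{proof}

\begin{remark}
{\rm
Our argument uses that an arc has only two endpoints, both in \eqref{eq:phi-shape} and in Lemma \ref{lem:cancellation}. For a finite union of arcs, Lemma \ref{lem:main-terms} and Proposition \ref{prop:quadratic} still apply, but the contributions of the endpoints can cancel to higher order. We have not determined the domain of meromorphy in that case.
}
\end{remark}

\end{document}
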